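\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage{algorithm,algorithmic}
\usepackage[round]{natbib}
\usepackage{hyperref}
\usepackage[sc]{mathpazo}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{standingass}{Standing Assumption}
\newtheorem{remark}{Remark}
\newcommand{\A}{\mathcal{A}}

\title{Collective tree exploration by perturbed utility Markovian routing:\\ a polylogarithmic competitive ratio}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In collective tree exploration, $k$ communicating robots must traverse an unknown tree with $n$ nodes and depth $D$. The best competitive ratio known to us is $O(\sqrt{k})$, against a lower bound of $\Omega(\log k/\log\log k)$. This paper gives a deterministic algorithm that needs $2n/k+O(D\log^2 k)$ rounds and is therefore $O(\log^2 k)$-competitive. As the basis of the algorithm, we first load the team onto the discovered tree with a perturbed utility Markovian choice model whose Tsallis exponent is about $1+1/\log_2 k$. The value of this model at the root pays for all rerouting of the fractional load, up to a factor $O(\log^2 k)$. We then convert the load into positions of individual robots with only a constant-factor loss. The algorithm also works when an adversary decides which robot moves next, and it then makes $2n+O(kD\log^2 k)$ moves. Together with a known lower bound, this shows that the competitive ratio of asynchronous exploration with complete communication is $\Theta(\log^2 k)$.
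\end{abstract}

\section{Introduction}\label{sec:intro}

Collective tree exploration is a basic model of parallel search in an unknown environment~\citep{fraigniaud2006}. A team of $k$ robots starts at the root of a tree with $n$ nodes and depth $D$, and discovers edges only by reaching their endpoints. With a map, the team could traverse every edge and return in $\Theta(n/k+D)$ rounds. The competitive ratio measures the worst-case factor lost without the map. The original algorithm has ratio $O(k/\log k)$. This was improved only after two decades, first by \citet{cosson2024mining} and then to $O(\sqrt{k})$ by \citet{cosson2024potential}. The best lower bound is $\Omega(\log k/\log\log k)$~\citep{dynia2007}. The main open question is whether the true ratio is polynomial or polylogarithmic in $k$.

Three difficulties stand in the way of a polylogarithmic bound. First, the team must spread over many branches, and the quadratic potential behind the $O(\sqrt k)$ ratio charges $k$ robots on one edge an amount of order $k^2$. Second, a robot that changes branch may walk one edge or $D$ edges. The rule that spreads the team must therefore react more slowly to choices that are more expensive to undo, at all length scales at once. Third, robots are indivisible. Entropic methods for related online problems produce probability distributions~\citep{bubeck2022,bai2025}, and a rounding error of one robot, repeated across a long path, can cost more than the entire budget.

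This paper resolves the question by treating exploration as a traffic assignment problem. We build on the perturbed utility Markovian choice model of \citet{yao2026}. In that model, a surplus function at each node defines a Bellman recursion, its gradient is the routing policy, and the optimal value is a potential whose derivatives are given by the link flows. We use a version of this construction that is equivariant under scaling of the costs. Its perturbation belongs to the Tsallis family, with an exponent so close to one that crowding changes the cost per robot by at most a factor of two.

Our contributions are the following.
\begin{enumerate}
\item \textit{A Markovian loading with bounded rerouting.} We show that when a branch is extended or removed, the load that has to retreat, weighted by distance, is $O(\log^2 k)$ times the increase of the root value. The root value never exceeds $2kD$.
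\item \textit{Rounding at constant cost.} We track the load with $k$ indivisible robots. The loss is a constant factor, whatever the depth and shape of the tree.
\item \textit{Exploration with a polylogarithmic ratio.} With $p=\lceil\log_2(2k)\rceil$, our algorithm makes at most $2(n-1)+46p^2kD$ moves under any activation order. In the synchronous model it explores and returns within $2(n-1)/k+47p^2D$ rounds. The resulting ratio $O(\log^2k)$ is optimal in the asynchronous model. In the synchronous model, a gap of $O(\log k\log\log k)$ remains.
\end{enumerate}

Section~\ref{sec:lit} discusses earlier work. Section~\ref{sec:model} defines the problem and the Markovian loading, and Section~\ref{sec:round} rounds the loading. Section~\ref{sec:alg} presents the algorithms and the main theorems. Section~\ref{sec:spec} explains the choice of surplus, and Section~\ref{sec:conclusion} concludes. Complete proofs are in the appendices.

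\section{Related literature}\label{sec:lit}

\subsection{Collective tree exploration}

Table~\ref{tab:bounds} lists guarantees for general teams. Besides competitive ratios, several works seek a bound $2n/k+f(k,D)$, whose first term is what the offline optimum needs on large trees. Other results cover particular regimes. \citet{dereniowski2015} explore in $O(D)$ rounds when $k\ge Dn^{1+\epsilon}$. \citet{ortolf2014} obtain a subpolynomial ratio that depends on $n$ and $D$ as well as $k$. For the asynchronous problem, \citet{cosson2025} prove a lower bound of $\Omega(\log^2k)$.

\begin{table}[htb]
\centering\small
\caption{Guarantees for synchronous exploration.}\label{tab:bounds}
\begin{tabular}{lll}
\toprule
 & Rounds & Competitive ratio\\
\midrule
\citet{fraigniaud2006} & $O(n/\log k+D)$ & $O(k/\log k)$\\
\citet{brass2011} & $2n/k+O((k+D)^k)$ & --\\
\citet{cosson2023} & $2n/k+O(D^2\log k)$ & --\\
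\citet{cosson2024mining} & $2n/k+k^{O(\log k)}D$ & $k/\exp(\Omega(\sqrt{\log k}))$\\
\citet{cosson2024potential} & $2n/k+O(kD)$ & $O(\sqrt k)$\\
This paper & $2n/k+O(D\log^2k)$ & $O(\log^2k)$\\
\bottomrule
\end{tabular}
\end{table}

The closest works are \citet{cosson2024mining} and \citet{cosson2024potential}, and we reuse their framework. From the first come the asynchronous model and the reduction, through locally greedy robots, to a game on a tree of targets (the tree-mining game). From the second come the use of a convex potential of the edge loads, the rule that an edge grows only while it holds two robots, and the creation of new branches with short edges. We reprove what we need. The new ingredients are the loading, its rerouting bound, and the rounding.

\subsection{Perturbed utility and regularized routing}

Markovian traffic models describe a route as a sequence of local choices~\citep{baillon2008}. \citet{yao2026} derive these choices from general convex surplus functions, including those of the Tsallis family, and obtain network flows by differentiating the optimal value. Length-weighted perturbations of link flows appear in \citet{fosgerau2022}, and choice probabilities proportional to a negative power of cost appear in the Weibull model of \citet{castillo2008}. We borrow these modeling ideas but invoke none of the theorems.

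In online algorithms, \citet{bubeck2022} use an entropic regularizer on an evolving tree to traverse layered graphs, and \citet{bai2025} obtain a ratio $O(\log^2w)$ for unweighted layered graphs of width $w$. In those problems the agent is randomized, and each layer is revealed without being visited. Here, every discovery requires a robot.

\section{Perturbed utility Markovian loading}\label{sec:model}

\subsection{Exploration as an online routing problem}

Let $T$ be a tree with root $r$, $n$ nodes and depth $D\ge1$, and let $T_v$ be the subtree rooted at $v$. All robots start at $r$ and share all information. Neither $n$ nor $D$ is known, and computation is free.

\begin{definition}[Exploration models]\label{def:models}
In the \emph{synchronous} model, the team sees the edges incident to occupied nodes, and in each round every robot may cross one edge. The cost is the number of rounds needed to traverse all edges and return to $r$.

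In the \emph{asynchronous} model, an adversary activates one robot at a time. The team learns whether an untraversed edge is incident to the node of that robot, and the robot then crosses one edge. The cost is the number of moves needed to traverse all edges.
\end{definition}

The synchronous offline optimum is at least $\max\{2(n-1)/k,2D\}$. An asynchronous algorithm is called $c(k)$-competitive if it makes at most $c(k)(n+kD)$ moves.

\begin{standingass}[Parameters]
We assume $k\ge2$ and set
\[
p=\lceil\log_2(2k)\rceil\ge2,\qquad \alpha=1+\frac1p,\qquad \Lambda=p\ln(2k)\le p^2\ln2 .
\]
For $z\ge0$, let $\omega(z)=(2z)^{1/p}$ and $\psi(z)=z\,\omega(z)$.
\end{standingass}

These choices give
\begin{equation}\label{eq:range}
1\le\omega(z)\le2\quad\text{and}\quad z\le\psi(z)\le2z\qquad\text{for }z\in[1/2,k].
\end{equation}

\subsection{Surplus function and induced choice map}

For a finite nonempty family of positive costs $R=(R_c)$, define
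\begin{equation}\label{eq:H}
H(R)=\Bigl(\sum_cR_c^{-p}\Bigr)^{-1/p},\qquad \pi_c=\Bigl(\frac{H(R)}{R_c}\Bigr)^p .
\end{equation}
In the utilities $Q_c=-\ln R_c$, the function $-\ln H=p^{-1}\ln\sum_ce^{pQ_c}$ is a convex surplus whose gradient is the probability vector $\pi$. In the costs themselves, $H$ solves a choice problem with a Tsallis perturbation.

\begin{lemma}[Surplus and choice map]\label{lem:H}
\leavevmode
\begin{enumerate}[nosep,label=\textup{(\roman*)}]
\item $H(R)$ is the minimum of $\sum_cx_c^\alpha R_c$ over probability vectors $x$, attained at $\pi$. In particular, $H(R)\le\min_cR_c$.
\item $\pi_c^{1/p}R_c=H(R)$, \ $\partial H/\partial R_c=\pi_c^\alpha$, \ and \ $\partial\ln\pi_c/\partial R_c=-p(1-\pi_c)/R_c$.
\end{enumerate}
\end{lemma}

The proof is in Appendix~\ref{app:H}.

\subsection{Bellman recursion and link loads}

Let $\A$ be a finite tree with root $r$, in which the edge from each $v\ne r$ to its parent has length $d_v>0$. For an ancestor $u$ of $b$, let $(u,b]$ be the set of nodes on the path from $u$ to $b$, excluding $u$. Put $H_v=0$ at the leaves, and recursively
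\begin{equation}\label{eq:bellman}
R_v=d_v+H_v,\qquad H_u=H\bigl((R_v)_{v\text{ child of }u}\bigr).
\end{equation}
Let $\pi_v$ be the probability \eqref{eq:H} of choosing $v$ at its parent $u$. The \emph{loads} are $z_r=k$ and $z_v=\pi_vz_u$. The \emph{price} at $u$ and the \emph{root value} are
\[
\lambda_u=\omega(z_u)H_u,\qquad \Phi=\psi(k)H_r .
\]

\begin{proposition}[Value and loads]\label{prop:value}
\leavevmode
\begin{enumerate}[nosep,label=\textup{(\roman*)}]
\item \textbf{Equal prices:} If $v$ is a child of $u$ and $b$ is a leaf below $u$, then
\begin{equation}\label{eq:price}
\lambda_u=\omega(z_v)R_v=d_v\omega(z_v)+\lambda_v,\qquad \lambda_u=\sum_{w\in(u,b]}d_w\omega(z_w).
\end{equation}
\item \textbf{Optimality:} $\Phi$ is the minimum of $\sum_{v\ne r}d_v\psi(x_v)$ over flows $x$ of value $k$ from $r$ to the leaves. If some leaf is within distance $D$ of $r$, then $\Phi\le2kD$.
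\item \textbf{Derivatives:} For a leaf $\ell\neq r$ and $v\in(r,\ell]$,
\[
\frac{\partial R_v}{\partial d_\ell}=\frac{\psi(z_\ell)}{\psi(z_v)},\qquad \frac{\partial\Phi}{\partial d_\ell}=\psi(z_\ell).
\]
\end{enumerate}
\end{proposition}
\begin{proof}[Proof sketch]
Each claim follows by applying Lemma~\ref{lem:H} along the recursion. See Appendix~\ref{app:value}.
\end{proof}

\subsection{Response of the loads to changes in the tree}

The next result is the central estimate. It compares the load that retreats when a leaf edge grows with the gain $\psi(z_\ell)$ in root value.

\begin{proposition}[Growth of a leaf]\label{prop:growth}
Let $\ell$ be a leaf with parent $u$, and let a dot denote the derivative with respect to $d_\ell$.
\begin{enumerate}[nosep,label=\textup{(\roman*)}]
\item $\dot z_v\le0$ for $v\in(r,\ell]$, and $\dot z_v\ge0$ for all other $v$.
\item $-d_\ell\dot z_\ell\le pz_\ell$.
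\item If $z_u\ge1/2$, then $-\sum_{v\in(r,u]}d_v\dot z_v\le\Lambda\,\psi(z_\ell)$.
\end{enumerate}
\end{proposition}
\begin{proof}[Proof sketch]
The choice of $v\in(r,u]$ at its parent reacts at a rate proportional to $p(1-\pi_v)/R_v$. The distance over which the displaced load retreats is at most $R_v$, so the length scale cancels. What remains is $p\sum_v(1-\pi_v)\le p\ln(k/z_u)$. See Appendix~\ref{app:growth}.
\end{proof}

Suppose that $\ell$ is not the only leaf, and let $u$ be its lowest ancestor that has another leaf below it. We call $(u,\ell]$ the \emph{stem} of $\ell$.

\begin{proposition}[Removal of a leaf]\label{prop:removal}
Suppose every leaf has load at least $1/2$. Let $(u,\ell]$ be a stem of total length $s$, and let $z'$ and $\Phi'$ be the loads and root value after it is deleted.
\begin{enumerate}[nosep,label=\textup{(\roman*)}]
\item Every leaf below $u$ is within distance $2s$ of $u$.
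\item $z'_v\le z_v$ on $(r,u]$, and $z'_v\ge z_v$ at all other remaining nodes. Moreover,
$\sum_{v\in(r,u]}d_v(z_v-z'_v)\le\Lambda(\Phi'-\Phi)$.
\item $sz_\ell\le p(\Phi'-\Phi)$.
\end{enumerate}
\end{proposition}
\begin{proof}[Proof sketch]
Part (i) follows from equal prices. For the rest, let the length of the stem tend to infinity and integrate Proposition~\ref{prop:growth}. See Appendix~\ref{app:removal}.
\end{proof}

\section{Rounded Markovian loading}\label{sec:round}

\subsection{Assignments and their cost}

From now on, $\A$ is an \emph{active tree}: all lengths lie in $(0,1]$, and only leaf edges can be shorter than $1$. A leaf is \emph{complete} if its edge has length $1$. The root counts as a complete leaf when it is the only node.

Each robot is \emph{assigned} to a leaf. Let $y_v$ be the number of robots assigned to leaves in the subtree of $v$, and define the \emph{excess} $e_v=y_v-z_v$. Thus $e_r=0$, and the excess of an internal node is the sum of the excesses of its children. A node is \emph{overfull} if $e_v\ge3/2$.

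Each robot also has a \emph{marker}, placed at the lower end of the edge of its leaf. A marker moves down when that edge grows, and follows the tree path when the robot is reassigned. Let $W$ be the total distance traveled by the markers, and let $U$ be the part traveled toward the root. If the depth of $\A$ never exceeds $D$, then
\begin{equation}\label{eq:WU}
W\le2U+kD,
\end{equation}
because downward travel minus upward travel equals the sum of the current marker depths. It therefore suffices to pay for upward travel. We do so with the one-sided potential
\[
\Psi=\sum_{v\ne r}d_v\,(e_v-1)_+ .
\]

\subsection{Elementary operations}

The loads are always those of the current active tree. We use four operations.
\begin{enumerate}[label=\textup{(O\arabic*)}]
\item \textbf{Transfer} from an overfull leaf $\ell$. Walk up from $\ell$ to the first node $u$ that is not overfull. Walk down from $u$ to a leaf $b$, always choosing a child of negative excess. Reassign one robot from $\ell$ to $b$.
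\item \textbf{Extension} of an incomplete leaf $\ell$ that has $y_\ell\ge2$ and is not overfull. Increase $d_\ell$ until $\ell$ becomes complete or overfull.
\item \textbf{Split} of a complete leaf $\ell$, not overfull, into $c$ children, where $1\le c\le y_\ell-1$. Distribute its robots so that the counts of the children differ by at most one. Give the children a common length $\delta\in(0,1]$ such that, for all common lengths in $(0,\delta]$, each child has load at least $1/2$ and is not overfull.
\item \textbf{Removal} of a leaf $\ell$ that is not overfull and is not the only leaf. If its stem is $(u,\ell]$, reassign all its robots to any one leaf $b\ne\ell$ below $u$, and delete the stem.
\end{enumerate}

\begin{proposition}[Cost of the operations]\label{prop:ops}
Suppose every leaf has load at least $1/2$. Then each of \textup{(O1)--(O4)} is well defined, keeps all leaf loads at least $1/2$, and does not lower the load of any existing leaf other than $\ell$. With $\kappa=2\Lambda+20p$, the changes it causes satisfy
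\begin{equation}\label{eq:ledger}
\Delta U+2\,\Delta\Psi\le\kappa\,\Delta\Phi .
\end{equation}
\end{proposition}
\begin{proof}[Proof sketch]
A transfer lowers $\Psi$ by at least half of its upward length, and its downward part leaves $\Psi$ unchanged. The other operations are paid for by Propositions~\ref{prop:growth} and~\ref{prop:removal}. See Appendix~\ref{app:ops}.
\end{proof}

\section{Exploration algorithms}\label{sec:alg}

The algorithm has an inner loop that updates the active tree and the assignment, and an outer loop that moves the robots.

\subsection{Inner loop: updating the assignment}

\begin{definition}[Settled state]
An active tree with an assignment is \emph{settled} if every leaf has load at least $1/2$, holds at least one robot and is not overfull, and every incomplete leaf holds exactly one robot.
\end{definition}

The initial state, with $\A=\{r\}$ and all robots assigned to $r$, is settled. A \emph{request} names a leaf $\ell$ and $c$ of its robots, where $0\le c\le y_\ell-1$. The named robots are \emph{pinned}, and the other robots of $\ell$ are \emph{free}. A request with $c=0$ is allowed only if $\ell$ is not the only leaf. Algorithm~\ref{alg:update} serves a request.

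\begin{algorithm}[htb]
\caption{Update of the assignment}\label{alg:update}
\begin{algorithmic}[1]
\REQUIRE a settled state and a request at $\ell$ with $c$ pinned robots
\IF{$c\ge1$}
\STATE split $\ell$ into $c$ children, with one pinned robot on each \hfill (O3)
\ELSE
\STATE remove $\ell$ \hfill (O4)
\ENDIF
\WHILE{the state is not settled}
\IF{some leaf is overfull}
\STATE transfer a free robot from it \hfill (O1)
\ELSE
\STATE extend an incomplete leaf that holds at least two robots \hfill (O2)
\ENDIF
\ENDWHILE
\end{algorithmic}
\end{algorithm}

\begin{theorem}[Total cost of the updates]\label{thm:update}
Consider any sequence of requests from the initial state in which no node is created more than $D$ edges below $r$. Every call of Algorithm~\ref{alg:update} is well defined and ends in a settled state. Apart from placing the pinned robots on the new children, it reassigns only free robots. At all times,
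\[
W\le46\,p^2kD .
\]
\end{theorem}
\begin{proof}[Proof sketch]
Summing \eqref{eq:ledger} gives $U\le\kappa\Phi\le2\kappa kD$. This bounds $W$ and also the number of transfers in a call. See Appendix~\ref{app:update}.
\end{proof}

\subsection{Outer loop: moving the robots}

In Algorithm~\ref{alg:explore}, the nodes of $\A$ are discovered nodes of $T$. A robot explores whenever it can and otherwise walks toward its leaf. When it reaches that leaf and finds nothing to explore, it issues a request.

\begin{algorithm}[htb]
\caption{Response to the activation of robot $i$}\label{alg:explore}
\begin{algorithmic}[1]
\IF{an untraversed edge is incident to the node of $i$}
\STATE cross such an edge \hfill (exploring move)
\ELSE
\IF{$i$ is at its assigned leaf $\ell$}
\STATE let $v_1,\dots,v_c$ be the children of $\ell$ in $T$ whose subtrees contain a robot
\STATE \textbf{if} $c=0$ and $\ell$ is the only leaf of $\A$ \textbf{then} halt the exploration
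\STATE run Algorithm~\ref{alg:update} at $\ell$ with new children $v_1,\dots,v_c$, pinning the robot in $T_{v_j}$ to $v_j$
\ENDIF
\STATE cross one edge toward the leaf now assigned to $i$ \hfill (routing move)
\ENDIF
\end{algorithmic}
\end{algorithm}

\begin{theorem}[Asynchronous exploration]\label{thm:async}
For every tree and every activation order, Algorithm~\ref{alg:explore} halts with all edges traversed after at most
\[
2(n-1)+46\,p^2kD
\]
moves.
\end{theorem}
\begin{proof}[Proof sketch]
Consider the total distance between the robots and their markers. An exploring move raises it by at most one, a routing move lowers it by one, and the updates raise it by at most $W$ in total. See Appendix~\ref{app:async}.
\end{proof}

\subsection{Competitive ratios}

\begin{theorem}[Synchronous exploration]\label{thm:sync}
In the synchronous model, $k$ robots can deterministically explore every tree and return to its root within
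\[
\frac{2(n-1)}{k}+47\,p^2D
\]
rounds. The competitive ratio is at most $1+24p^2=O(\log^2k)$.
\end{theorem}
\begin{proof}[Proof sketch]
Each round simulates one activation of every robot. See Appendix~\ref{app:sync}.
\end{proof}

In particular, the number of rounds is within a factor $1+o(1)$ of the offline optimum whenever $n/(kD\log^2k)\to\infty$.

For the converse, we use the following theorem of \citet{cosson2025}: every deterministic asynchronous algorithm that explores all trees in at most $c(k)(n+kD)$ moves has $c(k)=\Omega(\log^2k)$, even with centralized communication. This is the only external result that we use, and it is needed only for the next corollary.

\begin{corollary}[Optimal asynchronous ratio]
The optimal competitive ratio of deterministic asynchronous tree exploration with complete communication is $\Theta(\log^2k)$. The term $O(kD\log^2k)$ in Theorem~\ref{thm:async} cannot be replaced by $o(\log^2k)\,kD$, even if $2(n-1)$ is replaced by $O(n)$.
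\end{corollary}
\begin{proof}
Theorem~\ref{thm:async} gives $c(k)\le46p^2$. A bound $Cn+g(k)kD$ gives $c(k)\le\max\{C,g(k)\}$, so the cited theorem forces $g(k)=\Omega(\log^2k)$.
\end{proof}

\section{Specification of the components}\label{sec:spec}

\subsection{Scale vs translation equivariance}

The surplus functions of \citet{yao2026} commute with adding a constant to all costs, whereas \eqref{eq:H} commutes with multiplying them by a constant. To see why this matters, let the root have two leaves, both at distance $s$, and lengthen one of them. Under a logit model with fixed scale $\mu$, load leaves that branch at rate $k/(4\mu)$. It retreats a distance $s$, so the cost rate is $ks/(4\mu)$, which is unbounded in $s$. Under \eqref{eq:H}, load leaves at rate $kp/(4s)$, and the cost rate is $kp/4$ for every $s$.

\subsection{Choice of the exponent}

The exponent balances two effects. The root value can be as large as $(2k)^{1/p}kD$, which favors a large $p$. The rerouting factor $\Lambda=p\ln(2k)$ favors a small $p$. The product $p(2k)^{1/p}$ is of order $\log k$ at its minimum, which is attained at $p=\ln(2k)$. The two logarithms in our bounds thus have different origins. One is the sensitivity $p$ of a single choice. The other is $\ln(k/z_u)$, which bounds the total amount of branching on a path whose load stays above $1/2$.

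\section{Conclusion}\label{sec:conclusion}

This paper shows that the competitive ratio of collective tree exploration is polylogarithmic in the team size. The team follows a perturbed utility Markovian loading of the discovered tree, the root value pays for rerouting, and a one-sided potential pays for rounding. The resulting ratio $O(\log^2k)$ is optimal for asynchronous robots.

Two questions remain. In the synchronous model, the optimal ratio lies between $\Omega(\log k/\log\log k)$ and $O(\log^2k)$, and an improved upper bound would have to exploit simultaneous movement. In addition, our algorithm uses complete communication. We do not know whether a polylogarithmic ratio is possible when robots communicate only by leaving messages at nodes.

\appendix

\section{Deferred proofs from Section~\ref{sec:model}}

\subsection{Proof of Lemma~\ref{lem:H}}\label{app:H}

The identity $\pi_c^{1/p}R_c=H$ restates \eqref{eq:H}, and it gives $\sum_c\pi_c^\alpha R_c=H$. The exponents $\alpha$ and $p+1$ are conjugate. For a probability vector $x$, H\"older's inequality therefore yields
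\[
1=\sum_c(x_c^\alpha R_c)^{1/\alpha}R_c^{-1/\alpha}\le\Bigl(\sum_cx_c^\alpha R_c\Bigr)^{1/\alpha}\Bigl(\sum_cR_c^{-p}\Bigr)^{1/(p+1)},
\]
that is, $\sum_cx_c^\alpha R_c\ge H$. Taking $x$ to be a unit vector gives $H\le\min_cR_c$.

Differentiating \eqref{eq:H} gives $\partial H/\partial R_c=(H/R_c)^{p+1}=\pi_c^\alpha$. Hence $\partial\ln H/\partial R_c=\pi_c/R_c$. The last identity follows from $\ln\pi_c=p(\ln H-\ln R_c)$. \qed

\subsection{Proof of Proposition~\ref{prop:value}}\label{app:value}

\begin{enumerate}[label=\textup{(\roman*)}]
\item By Lemma~\ref{lem:H}(ii), $\omega(z_v)R_v=\omega(z_u)\pi_v^{1/p}R_v=\lambda_u$. By \eqref{eq:bellman}, $\omega(z_v)R_v=d_v\omega(z_v)+\lambda_v$. Summing along $(u,b]$ and using $\lambda_b=0$ gives the path formula.

\item We have $\psi(tx)=t^\alpha\psi(x)$. By induction from the leaves and Lemma~\ref{lem:H}(i), the least cost of sending $x$ units from $u$ to the leaves below it is $\psi(x)H_u$. Sending all $k$ units to a leaf within distance $D$ costs at most $\psi(k)D\le2kD$.

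\item By Lemma~\ref{lem:H}(ii) and the chain rule, for $v=r$ or any other proper ancestor $v$ of $\ell$,
\[
\frac{\partial H_v}{\partial d_\ell}=\prod_{w\in(v,\ell]}\pi_w^\alpha=\Bigl(\frac{z_\ell}{z_v}\Bigr)^\alpha=\frac{\psi(z_\ell)}{\psi(z_v)} .
\]
Together with $\partial R_\ell/\partial d_\ell=1$, this gives both formulas. \qed
\end{enumerate}

\subsection{Proof of Proposition~\ref{prop:growth}}\label{app:growth}

Write the path as $r=v_0,v_1,\dots,v_m=\ell$, and abbreviate $d_{v_i},z_{v_i},\pi_{v_i},R_{v_i},\lambda_{v_i}$ by $d_i,z_i,\pi_i,R_i,\lambda_i$. The values $R_v$ off this path do not depend on $d_\ell$. Since $z_i=k\pi_1\cdots\pi_i$, Lemma~\ref{lem:H}(ii) gives
\begin{equation}\label{eq:logder}
-\frac{\dot z_i}{z_i}=p\sum_{j=1}^{i}(1-\pi_j)\fr{\dot R_j}{R_j}\ge0,
\end{equation}
where $\dot R_j=\psi(z_\ell)/\psi(z_j)$ by Proposition~\ref{prop:value}(iii).

\begin{enumerate}[label=\textup{(\roman*)}]
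\item Equation~\eqref{eq:logder} proves the claim on the path. The price $\lambda_0=\omega(k)H_r$ is nondecreasing in $d_\ell$. For $1\le i<m$, we have $\lambda_i=\lambda_{i-1}-d_i\omega(z_i)$ with $d_i$ fixed and $z_i$ nonincreasing. By induction, $\lambda_i$ is nondecreasing for all $i<m$.

A child $v\ne v_{i+1}$ of $v_i$ has load $z_v=\frac12(\lambda_i/R_v)^p$ by \eqref{eq:price}, so this load is nondecreasing. The choice probabilities below $v$ do not change. Hence all loads in the subtree of $v$ are nondecreasing.

\item By \eqref{eq:price}, $z_\ell=\frac12(\lambda_{m-1}/d_\ell)^p$. Since $\lambda_{m-1}$ is nondecreasing, $\dot z_\ell/z_\ell\ge-p/d_\ell$.

\item The function $z/\omega(z)$ is increasing, and $z_i\le z_j$ for $i\ge j$. By \eqref{eq:price},
\[
\sum_{i=j}^{m}d_iz_i\le\frac{z_j}{\omega(z_j)}\sum_{i=j}^md_i\omega(z_i)=z_jR_j .
\]
Multiply \eqref{eq:logder} by $d_iz_i$, sum over $1\le i<m$, and exchange the order of summation:
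\[
-\sum_{i=1}^{m-1}d_i\dot z_i
=p\sum_{j=1}^{m-1}(1-\pi_j)\frac{\dot R_j}{R_j}\sum_{i=j}^{m-1}d_iz_i
\le p\,\psi(z_\ell)\sum_{j=1}^{m-1}(1-\pi_j)\frac{z_j}{\psi(z_j)} .
\]
For $j<m$ we have $z_j\ge z_u\ge1/2$, so $z_j\le\psi(z_j)$ by \eqref{eq:range}. Finally,
\[
\sum_{j=1}^{m-1}(1-\pi_j)\le\sum_{j=1}^{m-1}\ln\frac1{\pi_j}=\ln\frac{k}{z_u}\le\ln(2k). \tag*{\qed}
\]
\end{enumerate}

\subsection{Proof of Proposition~\ref{prop:removal}}\label{app:removal}

A node with a single child passes all its load to that child and has $H$ equal to the child's value $R$. We may therefore replace the stem by one edge of length $s$.

All loads lie in $[1/2,k]$. For a leaf $b$ below $u$, \eqref{eq:range} and \eqref{eq:price} give
\[
\sum_{w\in(u,b]}d_w\le\lambda_u=s\,\omega(z_\ell)\le2s,
\]
which is (i).

Now let the length $t$ of the stem increase from $s$ to infinity. The term $t^{-p}$ in the formula for $H_u$ vanishes in the limit, so the remaining loads and the root value converge to $z'$ and $\Phi'$. The signs in (ii) follow from Proposition~\ref{prop:growth}(i). The load of another leaf below $u$ never decreases, so $z_u\ge1/2$ throughout. We can thus integrate Proposition~\ref{prop:growth}(iii), using $d\Phi/dt=\psi(z_\ell(t))$, and obtain the inequality in (ii).

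Proposition~\ref{prop:growth}(ii) gives $z_\ell(t)\ge z_\ell(s)(s/t)^p$. Since $p\alpha=p+1$,
\[
\Phi'-\Phi=\int_s^\infty\psi(z_\ell(t))\,dt\ge\psi(z_\ell(s))\int_s^\infty\Bigl(\frac st\Bigr)^{p+1}dt=\frac{s\,\psi(z_\ell(s))}{p}\ge\frac{s\,z_\ell(s)}{p}.
\]
This is (iii). \qed

\section{Deferred proofs from Section~\ref{sec:round}}

\subsection{Proof of Proposition~\ref{prop:ops}}\label{app:ops}

We first record an estimate for growth. Suppose that all leaf loads are at least $1/2$, that the assignment is fixed, and that a leaf $\ell$ with $e_\ell\le3/2$ grows at unit rate. The potential $\Psi$ is locally Lipschitz in the lengths. It can rise only through the factor $d_\ell$ or through decreasing loads. By Proposition~\ref{prop:growth} and \eqref{eq:range}, its rate of increase is at most
\begin{equation}\label{eq:psidot}
(e_\ell-1)_+-\sum_{v\in(r,\ell]}d_v\dot z_v\le\tfrac12+pz_\ell+\Lambda\psi(z_\ell)\le(1+p+\Lambda)\psi(z_\ell)\le\frac\kappa2\,\dot\Phi .
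\end{equation}
If several such leaves grow together, the bounds add up by the chain rule and the subadditivity of the positive part. Growth causes no upward travel, so it satisfies \eqref{eq:ledger}.

\begin{enumerate}[label=\textup{(O\arabic*)}]
\item The node $u$ exists because $e_r=0$. Its child on the path to $\ell$ has excess at least $3/2>e_u$, so another child of $u$ has negative excess. An internal node of negative excess has a child of negative excess. Hence $b$ exists, and $u$ is the lowest common ancestor of $\ell$ and $b$.

On $(u,\ell]$, each excess is at least $3/2$ and drops by one, so $(e_v-1)_+$ drops by at least $1/2$. On $(u,b]$, each excess remains below $1$. No other excess changes. Thus $\Delta\Psi\le-\Delta U/2$, while the loads and $\Phi$ are unchanged.

\item Throughout the extension, $z_\ell\ge y_\ell-3/2\ge1/2$. The loads of the other leaves do not decrease, by Proposition~\ref{prop:growth}(i). Estimate \eqref{eq:psidot} gives \eqref{eq:ledger}.

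\item Let the children have common length $t>0$. Then $H_\ell=tc^{-1/p}$. As $t\to0$, the old loads, $\Phi$ and $\Psi$ tend to their values before the split, and the load of each child tends to $z_\ell/c$. Since $z_\ell>y_\ell-3/2$ and $y_\ell\ge c+1$,
\[
\frac{z_\ell}{c}>\frac{c-1/2}{c}\ge\frac12,\qquad
\Bigl\lceil\frac{y_\ell}{c}\Bigr\rceil-\frac{z_\ell}{c}<\frac{y_\ell+c-1}{c}-\frac{y_\ell-3/2}{c}=1+\frac1{2c}\le\frac32 .
\]
By continuity, a suitable $\delta$ exists. The loads of the other leaves are nondecreasing in $t$, by Proposition~\ref{prop:growth}(i). Integrating \eqref{eq:psidot} over $t\in(0,\delta]$ gives \eqref{eq:ledger}.

\item Let $s$ be the length of the stem. First move the robots while keeping the old loads. This gives $\Delta U=y_\ell s$. The counts rise only on $(u,b]$, which has length at most $2s$ by Proposition~\ref{prop:removal}(i). Hence $\Psi$ rises by at most $2y_\ell s$.

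Next delete the stem and update the loads. Dropping the terms of the stem does not raise $\Psi$. By Proposition~\ref{prop:removal}(ii), no remaining leaf loses load, and the new loads raise $\Psi$ by at most $\Lambda\Delta\Phi$. Since $y_\ell<z_\ell+3/2\le4z_\ell$, Proposition~\ref{prop:removal}(iii) yields
\[
\Delta U+2\Delta\Psi\le5y_\ell s+2\Lambda\Delta\Phi\le(20p+2\Lambda)\Delta\Phi. \tag*{\qed}
\]
\end{enumerate}

\section{Deferred proofs from Section~\ref{sec:alg}}

\subsection{Proof of Theorem~\ref{thm:update}}\label{app:update}

We argue by induction over the operations. Consider a call that starts in a settled state.

\emph{The operations are applicable.} The leaf $\ell$ is not overfull. If $c\ge1$, then $y_\ell\ge2$, so $\ell$ is complete. The first operation is therefore applicable. By Proposition~\ref{prop:ops}, all leaf loads remain at least $1/2$. Every leaf keeps at least one robot that is not free: a new leaf keeps its pinned robot, and an old leaf keeps all the robots it had. An unsettled state thus has an overfull leaf or an incomplete leaf with at least two robots.

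It remains to check that an overfull leaf $b$ holds a free robot. Let $y^0_b$ be the number of its robots that are not free. If $b$ is new or was incomplete at the start of the call, then $y_b^0=1$ and $y_b^0-z_b\le1/2$. Otherwise $b$ is not extended during the call, so its load has not decreased, and $y_b^0-z_b<3/2$. In both cases $y_b>y_b^0$.

\emph{Cost.} Initially $U=\Psi=\Phi=0$. Summing \eqref{eq:ledger}, and using $\Psi\ge0$ and Proposition~\ref{prop:value}(ii), gives
\begin{equation}\label{eq:U}
U\le\kappa\Phi\le2\kappa kD
\end{equation}
after every operation. By \eqref{eq:WU} and $p\ge2$,
\[
W\le(4\kappa+1)kD\le(8p^2\ln2+80p+1)kD\le46p^2kD .
\]

\emph{Termination.} After the first operation of a call, the set of edges is fixed and the lengths do not decrease. Each transfer therefore adds to $U$ at least a fixed positive amount. By \eqref{eq:U}, there are finitely many transfers. Each extension either completes a leaf or is followed by a transfer, so there are finitely many extensions as well. \qed

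\subsection{Proof of Theorem~\ref{thm:async}}\label{app:async}

\begin{lemma}[Abandoned subtrees]\label{lem:empty}
If the edge into $v$ has been traversed and $T_v$ contains no robot, then all edges of $T_v$ have been traversed.
\end{lemma}
\begin{proof}
Use induction on the height of $v$. Consider the last time a robot left $T_v$. That robot made a routing move from $v$, so all edges at $v$ had been traversed. The subtrees of the children of $v$ contained no robot at that time, so they were fully traversed by induction.
\end{proof}

We show that every request is valid and that the following invariants hold between activations:
\begin{enumerate}[nosep,label=\textup{(I\arabic*)}]
\item Every untraversed edge lies in $T_\ell$ for some leaf $\ell$ of $\A$.
\item For each leaf $\ell$ of $\A$, every robot located in $T_\ell$ is assigned to $\ell$.
\item The robot assigned to an incomplete leaf $\ell$ is located in $T_\ell$.
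\end{enumerate}
They hold initially.

\emph{Moves.} An exploring move stays inside one subtree $T_\ell$, by (I1). A routing move toward $\ell$ neither leaves $T_\ell$ nor enters the subtree of another leaf. Moves therefore preserve the invariants.

\emph{Validity of requests.} Suppose robot $i$ issues a request at $\ell$. A downward routing move uses an edge of the current active tree. No edge below $\ell$ has ever belonged to $\A$, because a node that has been split never becomes a leaf again. Each edge below $\ell$ has thus been crossed downward at most once. Consequently, each $T_{v_j}$ contains exactly one robot. By (I2), these $c$ robots are assigned to $\ell$. They differ from $i$, so $c\le y_\ell-1$. All nodes of $\A$ belong to $T$, so Theorem~\ref{thm:update} applies with the depth $D$ of $T$.

\emph{Updates.} At the time of the request, all edges at $\ell$ have been traversed. By Lemma~\ref{lem:empty}, the subtrees of the children other than $v_1,\dots,v_c$ are fully traversed. This preserves (I1). It also shows that the whole tree is traversed when the algorithm halts.

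A free robot lies in none of the $T_{v_j}$. By (I2), it does not lie in the subtree of any other old leaf either. Only free robots are reassigned, and each pinned robot is assigned to the child whose subtree contains it. This preserves (I2). After the update, an incomplete leaf holds exactly one robot, and that robot is not free. It is either a pinned robot or the robot of a leaf that was already incomplete. This preserves (I3). Finally, $\ell$ is no longer a leaf after the update, so the routing move of $i$ is well defined.

\emph{Counting moves.} Regard $T$ as a metric tree with unit edges. Place the marker of a robot assigned to $\ell$ on the edge into $\ell$, at distance $d_\ell$ from the parent of $\ell$. While $\A=\{r\}$, all markers are at $r$. All internal edges of $\A$ have length $1$, so marker distances in $\A$ and in $T$ agree.

Let $G\ge0$ be the sum of the distances between the robots and their markers. Initially $G=0$. An exploring move raises $G$ by at most one, and there are at most $n-1$ such moves. The updates raise $G$ by at most $W$ in total. A routing move toward a complete leaf lowers $G$ by one. A routing move toward an incomplete leaf $\ell$ starts strictly below $\ell$, by (I3), and also lowers $G$ by one.

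There are hence at most $n-1+W$ routing moves, and at most $2(n-1)+W$ moves in all. Theorem~\ref{thm:update} bounds $W$. Every activation produces a move unless the algorithm halts, so the algorithm halts within the stated bound. \qed

\subsection{Proof of Theorem~\ref{thm:sync}}\label{app:sync}

At the start of each round, the team simulates the activation of robots $1,\dots,k$ in this order, and then performs the $k$ resulting moves simultaneously. When robot $i$ is activated, it is still at the node it occupied at the start of the round. The team sees the edges at that node and knows which of them were crossed earlier, including in the simulation of the current round. It can therefore decide whether an untraversed edge is incident to that node. Algorithm~\ref{alg:explore} needs only this information, the traversed edges and the positions of the robots. It does not need the degrees of nodes first reached in the current round. The simulation is thus valid.

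By Theorem~\ref{thm:async}, the algorithm halts within $2(n-1)/k+46p^2D+1$ rounds. Returning to $r$ takes at most $D$ more rounds, and $D+1\le p^2D$. This gives the bound on the number of rounds. Dividing by $\max\{2(n-1)/k,2D\}$ gives a ratio of at most $1+47p^2/2\le1+24p^2$. \qed

\end{document}
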